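\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\Neu}{\mathcal N}
\newcommand{\HH}{\mathscr H}
\newcommand{\Lin}{\mathscr L}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rmin}{R_{\min}}
\newcommand{\Rmax}{R_{\max}}
\newcommand{\dd}{\,\mathrm d}
\allowdisplaybreaks

\begin{document}

\title{On sharp linear gravitational relaxation}
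\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decay of the force along radial solutions of the gravitational Vlasov-Poisson system, linearised around compactly supported equilibria. For small shells $\eta(E_0-E)_+^\mu(L-L_0)_+^\nu$ around a point mass, with $\mu>1$, $\nu>-\frac12$, and for $C^k$ data, we obtain the decay exponent $\min\{k,\mu,\nu+\frac52\}$. This is optimal among bounds uniform in $\eta$, and improves the exponent $\min\{k,\mu-1,\nu\}-1$ of Had\v zi\'c and Schrecker. We then remove both the point mass and the smallness. Every isotropic equilibrium with $\mu>2$, in particular every polytrope with $2<\mu<\frac72$, has at most finitely many oscillating modes. Smooth data orthogonal to them damp like $t^{-\min\{\mu,5/2\}}$, with a loss of at most one power if a mode is embedded in the essential spectrum. The proof uses a monotonicity property of the period, which we establish for all isotropic equilibria, and a Volterra equation for the force.
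\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A stellar system that is disturbed from equilibrium is expected to settle down again, although its stars do not collide. The mechanism proposed by Lynden-Bell~\cite{LB} is phase mixing: neighbouring orbits have different periods, so the perturbation winds up in phase-space and its field averages out. It is difficult to turn this picture into a decay rate, since all orbits are trapped and the field of the perturbation acts back on the galaxy. Had\v zi\'c and Schrecker~\cite{HS} obtained the first such rate for the linearised dynamics, around light shells orbiting a dominant point mass.

In this paper we find the optimal exponent in their theorem. We then extend the theorem, modulo finitely many oscillating modes, to galaxies that are held together by their own gravity alone.

In the variables $r=|x|$, $w=\frac{x\cdot v}{r}$, $L=|x\times v|^2$, the radial Vlasov-Poisson system with a central mass $M\ge0$ reads
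\begin{gather}
\pa_tf+w\pa_rf-\pa_r\Big(U_f-\frac Mr+\frac L{2r^2}\Big)\pa_wf=0,\\
\Delta U_f=4\pi\rho_f,\qquad \lim_{r\to\infty}U_f=0,\qquad \rho_f=\frac\pi{r^2}\int_0^\infty\!\!\int_\R f\dd w\dd L .
\end{gather}

\subsection{Steady states}

We consider steady states $\bar f=\eta\varphi(E,L)$, with potential $\bar U$ and density $\bar\rho$, where
\[
E=\tfrac12w^2+\Psi_L(r),\qquad \Psi_L(r)=\bar U(r)-\frac Mr+\frac L{2r^2}.
\]
We write $\varphi'=\pa_E\varphi$ and treat two classes.

\emph{Shells.} Here $M,L_0>0$, $\eta\ge0$, and
\[
\varphi=(E_0-E)_+^\mu(L-L_0)_+^\nu,\qquad \kappa:=E_0-\bar U(0)\in\Big(-\frac{M^2}{2L_0},0\Big).
\]
The parameters $M,L_0,\kappa,\mu,\nu$ are fixed and $\eta$ varies; see~\cite{HRSS1,St} for these states.

\emph{Isotropic states.} Here $M=L_0=\nu=0$, $\eta=1$, and $\varphi=(E_0-E)_+^\mu\,b(E)$, where $b$ is smooth and positive and $\varphi'<0$ for $E<E_0$. We assume that $\bar f$ is nontrivial and compactly supported. The main examples are the classical polytropes, $b\equiv1$ and $\mu<\frac72$, see~\cite{BT}.

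In both classes we assume $\mu>1$, $\nu>-\frac12$, and we set
\begin{equation}\label{E:BETA}
\beta:=\min\Big\{\mu,\nu+\frac52\Big\}>1 .
\end{equation}
The support is $\Omega=\{E\le E_0,\ L\ge L_0\}$, and its radial extent is $[\Rmin,\Rmax]$. Let $T(E,L)$ be the radial period, viewed also as a function of $(r,w,L)$. We shall use the \emph{monotonicity condition}
\begin{equation}\label{E:M}
\big(w\pa_w+2(L-L_0)\pa_L\big)T\ge c\Big(w^2+\frac{L-L_0}{r^2}\Big)\ \text{ on }\Omega,\ \text{ for some }c>0 .
\end{equation}
We prove in Proposition~\ref{P:MONO} that it holds for every isotropic state and for all shells with small $\eta$.

\subsection{Main results}

Writing the perturbation as $|\varphi'|f$, the linearised system is
\begin{equation}\label{E:LIN}
\pa_tf+\Lin f=0,\quad f(0)=f_0,\qquad \Lin=\T\LL,
\end{equation}
where $\T=w\pa_r-\Psi_L'(r)\pa_w$ and $\LL f=f+\eta U_{|\varphi'|f}$. Let $\HH$ be the complex $L^2$ space on $\Omega$ with weight $|\varphi'|$. Let $\HH_0$ be the orthogonal complement of the functions of $(E,L)$. On $\HH_0$ the form $\langle f_1,f_2\rangle_\LL=(\LL f_1,f_2)_\HH$ is an equivalent inner product, for which $\Lin$ is skew-adjoint (Lemma~\ref{L:ANTONOV}). Eigenvalues and orthogonality to eigenfunctions always refer to this operator on $\HH_0$. An eigenvalue is \emph{embedded} if it is not an isolated point of the spectrum.

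For $\ga>0$ we denote by $C^\ga(\Omega)$ the restrictions to $\Omega$ of H\"older functions, or of $C^k$ functions if $\ga=k\in\mathbb N$. Regularity is measured in $(r,w,L)$ for shells and in $(x,v)$ for isotropic states.

\begin{theorem}\label{T:SMALL}
Let $\mu>1$ and $\nu>-\frac12$. There exists $\eta_0>0$ such that the following holds for every shell with $0\le\eta<\eta_0$. If $0<\ga\le\beta$ and $f_0\in C^\ga(\Omega)\cap\HH_0$, then the solution of~\eqref{E:LIN} satisfies
\begin{equation}\label{E:MAIN}
\|\pa_RU_{|\varphi'|f}(t,\cdot)\|_{C^j([\Rmin,\Rmax])}\le\frac{C\|f_0\|_{C^\ga(\Omega)}}{(1+t)^{\ga-j}},\qquad 0\le j<\ga,
\end{equation}
with $C$ independent of $\eta$, $t$ and $f_0$.
\end{theorem}

The second theorem has no smallness assumption.

\begin{theorem}\label{T:LARGE}
Let $\mu>2$. Let $\bar f$ be any isotropic state, or a shell with arbitrary $\eta$ that satisfies~\eqref{E:M}.
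\begin{itemize}
\item[(i)] The operator $\Lin$ has at most finitely many eigenvalues, each of finite multiplicity.
\item[(ii)] Let $2<\ga\le\beta$ and let $f_0\in C^\ga(\Omega)\cap\HH_0$ be orthogonal to the eigenfunctions. Then
\[
\|\pa_RU_{|\varphi'|f}(t,\cdot)\|_{C^j([\Rmin,\Rmax])}\le\frac{C\|f_0\|_{C^\ga(\Omega)}}{(1+t)^{\ga'-j}},\qquad 0\le j<\ga',
\]
where $\ga'=\ga$ if no eigenvalue is embedded, and $\ga'=\ga-1$ otherwise.
\end{itemize}
\end{theorem}

For $C^k$ data the exponent in Theorem~\ref{T:SMALL} is $\min\{k,\mu,\nu+\frac52\}$. None of the three entries can be raised.

\begin{theorem}\label{T:SHARP}
\begin{itemize}
\item[(i)] Let $\mu\ge\nu+\frac52$ and let $\bar f$ be as in Theorem~\ref{T:LARGE}. There is a smooth $f_0\in\HH_0$, orthogonal to the eigenfunctions, such that
\[
\limsup_{t\to\infty}t^{\nu+\frac52}\|\pa_RU_{|\varphi'|f}(t,\cdot)\|_{C^0}>0 .
\]
\item[(ii)] For the shell with $\eta=0$ there is a smooth $f_0\in\HH_0$ such that
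\[
\limsup_{t\to\infty}t^{\mu}\|\pa_RU_{|\varphi'|f}(t,\cdot)\|_{C^0}>0 .
\]
\item[(iii)] Let $0<\ga\le\beta$. There is $c>0$ such that, for all shells with $\eta$ sufficiently small and all $t\ge1$, the map $f_0\mapsto\pa_RU_{|\varphi'|f}(t,\cdot)$ from $C^\ga(\Omega)\cap\HH_0$ to $C^0$ has norm at least $ct^{-\ga}$.
\end{itemize}
\end{theorem}

\begin{remark}
When the exponent in Theorem~\ref{T:SMALL} or~\ref{T:LARGE} exceeds $1$, the case $j=1$ shows that the density decays with that exponent lowered by one. Moreover $\pa_t(e^{t\T}f)=-\eta e^{t\T}(w\pa_rU_{|\varphi'|f})$ is then integrable in time, so $e^{t\T}f(t)$ converges uniformly to a scattering profile.
\end{remark}

\begin{remark}[What is not proved]
We do not exclude embedded eigenvalues for large states, and we do not know whether the loss in Theorem~\ref{T:LARGE} occurs. That theorem does not cover $\mu\le2$, hence not the King model; see however Remark~\ref{R:LOWMU}. When $\mu<\nu+\frac52$, we prove that the exponent $\mu$ is attained only at $\eta=0$. An individual steady state with $\eta>0$ may damp faster, since its period need not be constant on $\{E=E_0\}$.
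\end{remark}

The closest earlier result is~\cite[Theorem 1.1]{HS}. It concerns small shells with $\mu>2$, $\nu>1$, under the single-gap condition $\kappa>-2^{-2/3}M^2/(2L_0)$. For $C^k$ data it gives~\eqref{E:MAIN} with the exponent $K-1-j$, where $K=\min\{k,\mu-1,\nu\}$. Theorem~\ref{T:SMALL} gains at least one power of $t$, and at least two for smooth data. For instance, if $\mu=4$ and $\nu=2$, the bound $t^{-1}$ becomes $t^{-4}$. Damping without a rate for small shells was shown in~\cite{HRSS1,St}.

For states that are not small, the known results are of a spectral nature. Criteria for oscillating modes are given in~\cite{HRS,Ku}. Moreno, Rioseco and Van Den Bosch~\cite{MRV} identify the absolutely continuous spectrum of isotropic states and estimate the number of eigenvalues in the principal gap. Weder~\cite{We} develops a scattering theory in plane symmetry. To our knowledge, Theorem~\ref{T:LARGE} is the first decay rate for the linearised flow around a self-gravitating galaxy with no smallness assumption.

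For the pure transport equation $\pa_tf+\T f=0$, the rate $t^{-2}$ was proved in~\cite{HRSS2}, and it is asked in~\cite{HS} whether it can be improved without a point mass. For isotropic states with $\mu\ge\frac52$, Corollary~\ref{C:PT} and Section~\ref{S:SHARP} show that the exact rate is $t^{-5/2}$. Phase mixing near vacuum, including nonlinear results on long time intervals, is studied by Chaturvedi and Luk~\cite{CL} for the Kepler potential and by Eo~\cite{Eo} near Schwarzschild. Barr\'e and Yamaguchi~\cite{BY} relate algebraic damping exponents to singularities in action space. Faou, Horsin and Rousset~\cite{FHR} prove algebraic damping around inhomogeneous states of the HMF model.

\subsection{Strategy of the proof}

We work in time rather than with Stone's formula, and solve a Volterra equation for the force. This approach is familiar from~\cite{MV,FHR}.

\emph{The force as a velocity average.} The force generated by $\T h$ is the radial current of $h$, which is an integral over velocities at one point of space. The flow of $\T$ is a time change of a circle action that is regular up to the circular orbits. In the physical variables these orbits therefore need no special treatment, and we use neither normal forms nor analyticity.

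\emph{Monotonicity along rays.} Integration by parts in the velocity variables, and the exchange of radial derivatives for derivatives tangent to the level sets of the period, appear in various forms in~\cite{HS,CL,Eo}. We integrate along rays issuing from $v=0$, which preserves the boundary $\{L=L_0\}$. Only the two ends of each ray contribute: $E=E_0$ gives $t^{-\mu}$, and $v=0$ gives $t^{-\nu-5/2}$. In H\'enon's variables~\cite{He} the period is an average of a second divided difference. This shows that it increases along rays for every isotropic state.

\emph{Smoothing of the response.} A force of spatial frequency $N$ produces a response of size $N^{-1}$ that lasts for a time $N$. This is exactly borderline for the Volterra equation. Averaging over orbits gains a further factor $N^{-\eps}$, which lets us solve the equation with no loss of decay.

\emph{Large steady states.} The same gain reduces the problem to a Volterra equation with a matrix kernel. Antonov's inequality forces the poles of its resolvent on the imaginary axis to be simple, and they are precisely the eigenvalues.

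\medskip
\noindent{\bf Plan of the paper.} Section~\ref{S:PERIOD} treats the period function and derives the Volterra equation. Sections~\ref{S:PT} and~\ref{S:RESPONSE} estimate its source and its kernel. Theorems~\ref{T:SMALL} and~\ref{T:LARGE} are proved in Section~\ref{S:DECAY}, and Theorem~\ref{T:SHARP} in Section~\ref{S:SHARP}.

\section{The period function and the Volterra equation}\label{S:PERIOD}

Implicit constants may depend on the steady state, but for shells they are uniform in small $\eta$. We fix
\[
n:=\lfloor\beta\rfloor+1,\qquad\text{so that}\qquad \beta<n\le\mu+1<\mu+\nu+\tfrac32 .
\]

\subsection{A common description of the steady states}

We lift functions of $(r,w,L)$ to $\R^6$ by setting
\[
r=|x|,\qquad w=\frac{x\cdot v}r,\qquad L=L_0+|x\times v|^2,\qquad \Psi:=\Psi_{L_0}.
\]
For $L_0=0$ these are the original variables. In all cases
\[
E=\tfrac12|v|^2+\Psi(r),\qquad \dd v=\frac\pi{r^2}\dd w\dd L,\qquad \T=v\cdot\nabla_x-\nabla\Psi\cdot\nabla_v .
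\]
We identify $\Omega$ with the compact set $\{E\le E_0\}\subset\R^6$. All functions on it are \emph{radial}, that is, $O(3)$-invariant. The lift of a $C^\ga$ function is $C^\ga$. Condition~\eqref{E:M} becomes $v\cdot\nabla_vT\ge c|v|^2$, and
\begin{equation}\label{E:WEIGHT}
|\varphi'|=(E_0-E)^{\mu-1}|x\times v|^{2\nu}b_1(E)
\end{equation}
with $b_1$ smooth and positive.

Integrating in $v$ gives $\bar\rho=\eta r^{2\nu}(E_0-\Psi)_+^{\mu+\nu+3/2}b_2(\Psi)$ with $b_2$ smooth. By a bootstrap in the Poisson equation, $\Psi$ is a $C^{n+2}$ function of $x$ near the spatial support, and it is $C^\infty$ where $\Psi<E_0$. The flow $\Phi_t$ of $\T$ is therefore $C^{n+1}$.

For shells we subtract $\bar U(0)$ from $\bar U$ and from all energies, so that $\bar U\ge0$ and $E_0=\kappa$. Then $\bar\rho=O(\eta)$ is supported in the fixed compact interval $\{-\frac Mr+\frac{L_0}{2r^2}\le\kappa\}$. Hence $\bar U=O(\eta)$ in $C^{n+2}$ near this interval, and in every $C^j$ on compact subsets of its interior.

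\subsection{H\'enon's variables}

Following~\cite{He}, let
\[
s=|x|^2,\qquad p=x\cdot v,\qquad y(s)=2s\Psi(\sqrt s),\qquad \ell(s)=2Es-(L-L_0).
\]
A radial function depends only on $(s,p,E)$. Direct computation gives $p^2=\ell(s)-y(s)$ and, along the flow,
\begin{equation}\label{E:SP}
\dot s=2p,\qquad \dot p=2E-y'(s)=|v|^2-r\Psi'(r),\qquad \ddot p=-2y''(s)\,p .
\end{equation}
If $\bar m(r)$ is the mass of $\bar\rho$ inside radius $r$, then
\begin{equation}\label{E:YPP}
2y''=4\pi\bar\rho+\frac{M+\bar m(r)}{r^3},
\end{equation}
and the last term is bounded below on the support. In the isotropic case $\Psi$ is smooth and even near $r=0$, so $y$ extends smoothly to small $s<0$.

Thus $\ell-y$ is strictly concave. It has two zeros $s_-\le s_+$ in $[\Rmin^2,\Rmax^2]$, which coincide exactly for circular orbits. In terms of divided differences,
\begin{equation}\label{E:DD}
\begin{gathered}
\ell(s)-y(s)=(s-s_-)(s_+-s)\,y[s_-,s,s_+],\\
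y[s_0,s_1,s_2]=\int_\Delta y''(\tau_0s_0+\tau_1s_1+\tau_2s_2)\dd\tau\approx1,
\end{gathered}
\end{equation}
where $\Delta$ is the standard simplex, of area $\frac12$. Put $s_c=\frac12(s_++s_-)$ and $s_a=\frac12(s_+-s_-)$. The motion is given by
\begin{equation}\label{E:PHI}
s=s_c-s_a\cos\phi,\qquad p=s_a\,y[s_-,s,s_+]^{1/2}\sin\phi,\qquad \dot\phi=2\,y[s_-,s,s_+]^{1/2},
\end{equation}
and its period is
\begin{equation}\label{E:T}
T=\int_0^\pi y[s_-,s_c-s_a\cos\phi,s_+]^{-1/2}\dd\phi .
\end{equation}
Since $(\ell-y)'$ vanishes somewhere in $[s_-,s_+]$, we also have
\begin{equation}\label{E:AMP}
\big||v|^2-r\Psi'(r)\big|=|\dot p|\lesssim s_a .
\end{equation}

\begin{lemma}\label{L:TREG}
The function $T(E,L)$ is $C^{n+1}$ near the set of values attained in $\Omega$, and it is $C^\infty$ for $E<E_0$. For shells the $C^{n+1}$ bounds are uniform in small $\eta$, and $T$ converges in $C^1$ to the Kepler period $2\pi M(-2E)^{-3/2}$ as $\eta\to0$.
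\end{lemma}

\begin{proof}
Near a non-circular orbit the zeros $s_\pm$ are simple, hence $C^{n+2}$ in $(E,L)$. Moreover
\[
y[s_-,s,s_+]=\frac1{2s_a}\int_0^1\big(y'(s+\tau(s_+-s))-y'(s+\tau(s_--s))\big)\dd\tau
\]
is $C^{n+1}$. The claim then follows from~\eqref{E:T}.

On a circular orbit $|v|^2=r\Psi'(r)$. By strict convexity of $y-2E_0s$ we have $r\Psi'\ne0$ where $\Psi=E_0$. Circular orbits therefore stay away from $\{\Psi=E_0\}$, and $y$ is smooth near them. The three functions
\[
T,\qquad 2E=y[s_-,s_+],\qquad L-L_0=2Es_c-\tfrac12\big(y(s_+)+y(s_-)\big)
\]
are smooth in $(s_c,s_a)$ and even in $s_a$. By Whitney's theorem on even functions~\cite{Wh} they are smooth in $(s_c,s_a^2)$. The Jacobian of $(s_c,s_a^2)\mapsto(2E,L)$ at $s_a=0$ is $-\frac12y''(s_c)^2\ne0$. So $T$ is smooth in $(E,L)$ near circular orbits.

Each step is continuous with respect to $y$, in the norms in which $\bar U=O(\eta)$. This gives the statements about shells.
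\end{proof}

\subsection{Monotonicity of the period}

Write $v=\varrho\sigma$ with $\sigma\in\mathbb S^2$, and let $\xi=\frac12\varrho^2$. Then $E=\xi+\Psi(r)$ and $L=L_0+2\xi|x\times\sigma|^2$. Thus $T$ is $C^{n+1}$ in $(x,\xi)$, uniformly in $\sigma$, and~\eqref{E:M} says that $\pa_\xi T\ge c$.

\begin{prop}\label{P:MONO}
Condition~\eqref{E:M} holds for every isotropic state. It holds for shells with sufficiently small $\eta$, with $c$ independent of $\eta$.
\end{prop}

\begin{proof}
For small shells, $\pa_\xi T=\pa_ET+2|x\times\sigma|^2\pa_LT$ is close to the $E$-derivative of the Kepler period, which is positive.

For an isotropic state we regard $\bar\rho$ as a function of $s$. Then
\[
\pa_s\bar\rho=-\frac{\bar m}{2r^3}\int|\varphi'|\dd v<0\ \ \text{ for }0\le s<\Rmax^2,\qquad \frac{\bar m}{r^3}=4\pi\int_0^1\bar\rho(\tau^2s)\tau^2\dd\tau .
\]
By~\eqref{E:YPP}, $y'''\le-c<0$ on $[0,\Rmax^2]$. Now~\eqref{E:DD} and~\eqref{E:T} show that $T$, as a function of $(s_-,s_+)$, satisfies
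\begin{equation}\label{E:TPM}
\pa_{s_-}T\gtrsim1,\qquad \pa_{s_+}T\gtrsim1 .
\end{equation}

Fix $x$ and $\sigma$, and let $s_0=|x\times\sigma|^2\le r^2$. As $\xi$ varies, the line $\ell$ rotates about the point with abscissa $s_0$, since $\pa_\xi\ell(s')=2(s'-s_0)$. Because $\Psi$ is increasing,
\[
(\ell-y)(s_0)=2s_0\big(\Psi(r)-\Psi(\sqrt{s_0})\big)\ge0 .
\]
Hence $s_-\le s_0\le s_+$. On a non-circular orbit we differentiate $(\ell-y)(s_\pm)=0$ and use~\eqref{E:DD} to find
\[
\pa_\xi s_+=\frac{s_+-s_0}{s_a\,y[s_-,s_+,s_+]},\qquad \pa_\xi s_-=\frac{s_0-s_-}{s_a\,y[s_-,s_-,s_+]} .
\]
Both are nonnegative and their sum is $\gtrsim1$. By~\eqref{E:TPM}, $\pa_\xi T\gtrsim1$. This extends to circular orbits by continuity.
\end{proof}

\emph{Standing assumption.} From now on~\eqref{E:M} holds, and $\om:=1/T$. Thus $\pa_\xi\om\le-c<0$.

\subsection{The circle action and Antonov's inequality}

For a radial function $h$ and $z=(x,v)\in\Omega$ set
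\begin{gather*}
h^\sharp(z,\theta)=h\big(\Phi_{-\theta T(z)}z\big),\\
\Pi h=\int_0^1h^\sharp\dd\theta,\qquad \mathcal Rh=T\int_0^1\big(\tfrac12-\theta\big)h^\sharp\dd\theta .
\end{gather*}
The function $h^\sharp$ is $1$-periodic in $\theta$, and
\begin{equation}\label{E:SHARPID}
e^{-t\T}h(z)=h^\sharp(z,t\om(z)),\qquad \T\mathcal Rh=h-\Pi h .
\end{equation}
The orbit average $\Pi h$ is a function of $(E,L)$, and in particular it is even in $v$. We have $\HH_0=\ker\Pi=\operatorname{ran}\T$. Averaging test functions shows that smooth elements of $\HH_0$ are dense in $\HH_0$. By~\eqref{E:M} the level sets of $T$ are null, so $\T$ has no eigenvalue on $\HH_0$.

We say that $h$ \emph{has scale} $\Lambda\ge1$ if
\[
\|\pa^\alpha h\|_{L^\infty(\Omega)}\lesssim\Lambda^{|\alpha|},\qquad|\alpha|\le n+1 .
\]
By Lemma~\ref{L:TREG}, $\mathcal Rh$ and $h^\sharp(\cdot,\theta)$ then have scale $\Lambda$, uniformly in $\theta$.

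Define the current along the first coordinate axis,
\[
J[h](r)=4\pi\int v_1|\varphi'|\,h(re_1,v)\dd v,\qquad r\in\R .
\]
It is odd in $r$ and vanishes for $|r|\ge\Rmax$. It depends only on the part of $h$ that is odd in $v$. Since $\int|\varphi'|\T h\dd v=\operatorname{div}\int v|\varphi'|h\dd v$, and a radial vector field is determined by its divergence,
\begin{equation}\label{E:CURRENT}
\pa_rU_{|\varphi'|\T h}=J[h].
\end{equation}
Also, as $\int|\varphi'|\dd v$ is bounded, the Cauchy-Schwarz inequality gives
\begin{equation}\label{E:L2FORCE}
|\pa_rU_{|\varphi'|f}|\lesssim r^{-1/2}\|f\|_\HH .
\end{equation}

The next lemma is Antonov's inequality~\cite{An}. We recall the classical argument, for which see e.g.~\cite{LMR,MRV}.

\begin{lemma}\label{L:ANTONOV}
On $\HH_0$ we have $\langle f,f\rangle_\LL\approx\|f\|_\HH^2$, and $e^{-t\Lin}$ is a unitary group for $\langle\cdot,\cdot\rangle_\LL$.
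\end{lemma}

\begin{proof}
Let $U=U_{|\varphi'|f}$, so that $\langle f,f\rangle_\LL=\|f\|_\HH^2-\frac\eta{4\pi}\|\nabla U\|_{L^2}^2$. The part of $f$ that is odd in $v$ does not contribute to $U$. So we may assume $f=\T h$ with $h$ odd in $v$.

On a half orbit from $s_-$ to $s_+$, the function $p$ is a positive solution of $\ddot p+2y''p=0$ that vanishes at both ends. It is thus the Dirichlet ground state. Since $h$ also vanishes at both ends, $\int|\dot h|^2\dd t\ge\int2y''|h|^2\dd t$.

By~\eqref{E:YPP}, $4\pi\bar\rho\le2c_0y''$ for some $c_0<1$. Using~\eqref{E:CURRENT}, Cauchy-Schwarz and $\eta\int w^2|\varphi'|\dd v=\bar\rho$, we obtain
\[
\frac\eta{4\pi}\|\nabla U\|_{L^2}^2\le\iint4\pi\bar\rho\,|\varphi'||h|^2\dd x\dd v\le c_0\|\T h\|_\HH^2 .
\]
Finally, $\Lin-\T$ is bounded by~\eqref{E:L2FORCE}, so $\Lin$ generates a group. The group preserves $\HH_0$, and it preserves the form because $\operatorname{Re}(\T\LL f,\LL f)_\HH=0$.
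\end{proof}

\subsection{The Volterra equation and function spaces}

Fix $R_*>\Rmax$, independent of $\eta$. Let $X$ be the space of continuous, odd, $2R_*$-periodic functions with the supremum norm. Forces and currents are regarded as elements of $X$. For $u\in X$ let $V_u(x)=\int_0^{|x|}u$ and
\[
K(t)u=-\eta J[e^{-t\T}V_u],\qquad \K g(t)=\int_0^tK(t-\tau)g(\tau)\dd\tau .
\]
The family $K(t)$ is bounded and strongly continuous on $X$.

Let $f_0=\T h_0$ with $f_0$ and $h_0$ continuous, for example $h_0=\mathcal Rf_0$. By Duhamel's formula and~\eqref{E:CURRENT}, the force $g(t)=\pa_rU_{|\varphi'|f(t)}$ solves
\begin{equation}\label{E:VOLTERRA}
g=S+\K g,\qquad S(t)=J[e^{-t\T}h_0].
\end{equation}
Here $S$ is the force of the pure transport solution. Equation~\eqref{E:VOLTERRA} has a unique solution in $C([0,\infty);X)$. Inserting this solution in Duhamel's formula produces the solution of~\eqref{E:LIN}.

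Let $\DD=\{1,2,4,\dots\}$. For $N\in\DD$ let $P_N$ be smooth Littlewood-Paley projections on $X$. The operator $P_N$ retains the modes $\sin(\pi jr/R_*)$ with $N/2<j<2N$, and $\sum_{N\in\DD}P_N=\mathrm{Id}$. We use the convention $P_0:=\mathrm{Id}$. Let $\X^\ga$ be the Banach space of continuous $g:[0,\infty)\to X$ with
\[
\|g\|_{\X^\ga}=\sup_{t\ge0}\ \sup_{N\in\DD\cup\{0\}}(1+t+N)^\ga\|P_Ng(t)\|_\infty<\infty .
\]
Taking $N=0$ if $j=0$, and summing $N^j(1+t+N)^{-\ga}$ over $\DD$ if $j>0$, we get
\begin{equation}\label{E:EMBED}
\|g(t)\|_{C^j}\lesssim(1+t)^{j-\ga}\|g\|_{\X^\ga},\qquad0\le j<\ga .
\end{equation}
We shall often use the elementary bound
\begin{equation}\label{E:CONV}
\int_0^a(1+a-\tau)^{-\beta}(1+\tau)^{-\ga}\dd\tau\le C_\beta(1+a)^{-\ga},\qquad a\ge0,\quad0\le\ga\le\beta,
\end{equation}
which follows by splitting the integral at $a/2$.

\section{Decay for the pure transport equation}\label{S:PT}

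We fix $\beta'$ with $\beta<\beta'<\min\{n,2\nu+4\}$. In this section and the next, $x=re_1$, $v=\varrho\sigma$, $\xi=\frac12\varrho^2$, and $d=E_0-E=E_0-\Psi(|r|)-\xi$. By~\eqref{E:WEIGHT},
\begin{gather*}
4\pi v_1|\varphi'|\dd v=W(r,\xi)\,\sigma_1(1-\sigma_1^2)^\nu\dd\xi\dd\sigma,\\
W=4\pi|r|^{2\nu}(2\xi)^{1+\nu}d^{\mu-1}b_1(E).
\end{gather*}
The factor $|r|^{2\nu}$ is smooth on the support in both classes. The angular factor is integrable and will never be differentiated. For $a=a(r,\xi,\sigma,\theta)$, $1$-periodic in $\theta$, set
\[
I[a](t,r)=\int_{\mathbb S^2}\int_{\xi>0,\,d>0}a(r,\xi,\sigma,t\om)\dd\xi\ \sigma_1(1-\sigma_1^2)^\nu\dd\sigma .
\]
Suppose that $a$ vanishes at both ends of the $\xi$-interval. Integration by parts in $\xi$ gives
\begin{align}
\pa_rI[a]&=I\Big[\pa_ra-\pa_\xi\Big(\frac{\pa_r\om}{\pa_\xi\om}\,a\Big)\Big],\label{E:IBPR}\\
I[\pa_\theta a]&=-\frac1t\,I\Big[\pa_\xi\Big(\frac a{\pa_\xi\om}\Big)\Big].\label{E:IBPT}
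\end{align}
On the right-hand sides, the derivatives are taken at fixed $\theta$.

\begin{prop}\label{P:KEY}
Let $h$ be a radial function of scale $\Lambda$. For $t\ge0$ and $N\in\DD\cup\{0\}$,
\[
\big\|P_NJ[e^{-t\T}h]\big\|_\infty\lesssim\Lambda^{1-\beta}Z^{-\beta}+Z^{-\beta'},\qquad Z=1+\frac{t+N}\Lambda .
\]
\end{prop}

\begin{proof}
\emph{Step 1. The amplitude.} Let $a$ be the part of $h^\sharp$ that is odd in $v$. Since $\om$ is even in $v$,~\eqref{E:SHARPID} gives $J[e^{-t\T}h]=I[Wa]$. Since $\Pi h$ is even in $v$, the function $a$ has mean zero in $\theta$.

For $i+j\le n$ we have $|\pa_r^j\pa_\varrho^ia|\lesssim\Lambda^{i+j}$. As $a$ vanishes at $\varrho=0$, also $|\pa_r^ja|\lesssim\Lambda^{j+1}\varrho$. For $i\ge1$, the operator $\pa_\xi^i$ is a linear combination of $\varrho^{i'-2i}\pa_\varrho^{i'}$ with $1\le i'\le i$. Therefore
\begin{equation}\label{E:SYMBOL}
|\pa_r^j\pa_\xi^ia|\lesssim\min\{1,\Lambda\varrho\}\,\Lambda^j\big(\varrho^{-2}+\Lambda\varrho^{-1}\big)^i,\qquad i+j\le n .
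\end{equation}

\emph{Step 2. Cutting off the ends of the rays.} Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$, and $\chi=1$ on $[2,\infty)$. For $H\in\Lambda\DD$ define
\[
\xi_H=\max\{H^{-1},\Lambda^2H^{-2}\},\qquad \chi_H=\chi(Hd)\,\chi(\xi/\xi_H).
\]
Put $\psi_\Lambda=\chi_\Lambda$, and $\psi_H=\chi_H-\chi_{H/2}$ for $H>\Lambda$. Then $\sum_H\psi_H=1$ on $\{\xi>0,\,d>0\}$.

On the support of $\psi_H$ the quantities $d^{-1}$, $\xi^{-1}$, $\Lambda\varrho^{-1}$ and $\Lambda$ are all $\lesssim H$. By~\eqref{E:SYMBOL}, for $i+j\le n$,
\[
|\pa_r^j\pa_\xi^i(\psi_HWa)|\lesssim H^{i+j}\,\xi^{1+\nu}d^{\mu-1}\min\{1,\Lambda\xi^{1/2}\}\,\mathbf 1_{\operatorname{supp}\psi_H}.
\]
If $H>\Lambda$, then $d\le4/H$ or $\xi\le8\xi_H$ on that support. The $\xi$-integral of the right-hand side is thus $\lesssim H^{i+j}m_H$, where
\begin{equation}\label{E:MH}
m_H:=H^{-\mu}+\Lambda H^{-\nu-\frac52}+(\Lambda/H)^{2\nu+4}\lesssim\Lambda H^{-\beta}+(\Lambda/H)^{\beta'} .
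\end{equation}
The same is true for $H=\Lambda$, because $m_\Lambda\ge1$.

\emph{Step 3. Summation.} Let $G_H=I[\psi_HWa]$. The functions $\pa_r\om$ and $1/\pa_\xi\om$ are bounded in $C^n$. Applying~\eqref{E:IBPR} $n$ times gives $\|\pa_r^nG_H\|_\infty\lesssim m_HH^n$. We may also apply~\eqref{E:IBPT} $n$ times, each time to the antiderivative in $\theta$ with mean zero. This gives $\|G_H\|_\infty\lesssim m_H\min\{1,(H/t)^n\}$. Together, these bounds imply
\[
\|P_NG_H\|_\infty\lesssim m_H\Big(1+\frac{t+N}H\Big)^{-n}.
\]
For $0<q<n$ we have $\sum_{H\in\Lambda\DD}H^{-q}\big(1+\frac{t+N}H\big)^{-n}\lesssim(\Lambda Z)^{-q}$. We use this with $q=\beta$ and $q=\beta'$, and conclude by~\eqref{E:MH}.
\end{proof}

\begin{corollary}\label{C:PT}
Let $0<\ga\le\beta$ and $f_0\in C^\ga(\Omega)\cap\HH_0$. The force of the pure transport solution satisfies $\|S\|_{\X^\ga}\lesssim\|f_0\|_{C^\ga}$.
\end{corollary}

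\begin{proof}
Let $\|f_0\|_{C^\ga}=1$. Extend $f_0$ to a radial $C^\ga$ function on $\R^6$. A rotation-invariant Littlewood-Paley decomposition gives $f_0=\sum_{\Lambda\in\DD}\Lambda^{-\ga}f_\Lambda$, with $f_\Lambda$ radial and of scale $\Lambda$. Apply Proposition~\ref{P:KEY} to each $\mathcal Rf_\Lambda$. With $\Theta=1+t+N$,
\[
\|P_NS(t)\|_\infty\lesssim\sum_{\Lambda\in\DD}\Big(\Lambda^{1-\ga}(\Lambda+\Theta)^{-\beta}+\Lambda^{\beta'-\ga}(\Lambda+\Theta)^{-\beta'}\Big).
\]
The terms with $\Lambda>\Theta$ add up to $O(\Theta^{-\ga})$. So do the others, because $\beta'>\ga$ and $\sum_{\Lambda\le\Theta}\Lambda^{1-\ga}\lesssim\Theta^{\beta-\ga}$. The last bound holds also for $\ga=\beta$, since $\beta>1$.
\end{proof}

\section{Response estimates}\label{S:RESPONSE}

The kernel $K$ acts on functions of $x$ alone. For such functions Proposition~\ref{P:KEY} can be improved at times $t\ll\Lambda$.

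\begin{lemma}[Averaging over orbits]\label{L:AVERAGE}
Let $V=V(|x|)$ be $C^2$, with $|V|\le1$ and $|\nabla V|\le N$, where $N\ge1$. Then $\|J[e^{-t\T}V]\|_\infty\lesssim N^{1/2}t^{-1}$.
\end{lemma}

\begin{proof}
We first claim that, on a non-circular orbit and for $0\le\theta\le1$,
\begin{equation}\label{E:VDC}
\Big|\int_0^\theta\pa_\varrho V^\sharp(z,\theta')\dd\theta'\Big|\lesssim(N/s_a)^{1/2}.
\end{equation}
The integrand is $O(N)$, so we may assume $Ns_a\ge1$. Let $\delta=(Ns_a)^{-1/2}$, and recall the angle $\phi$ from~\eqref{E:PHI}, for which $|\pa_\theta\phi|\approx1$. The set where $|\sin\phi|<\delta$ contributes $O(N\delta)$.

The complement consists of at most three intervals. Since $V^\sharp$ is a function of $s^\sharp$, on these intervals
\[
\pa_\varrho V^\sharp=\frac{\pa_\varrho s^\sharp}{\pa_\theta s^\sharp}\,\pa_\theta V^\sharp .
\]
By~\eqref{E:SP},~\eqref{E:PHI} and~\eqref{E:AMP}, we have $|\pa_\theta s^\sharp|\approx s_a|\sin\phi|$ and $|\pa_\theta^2s^\sharp|\lesssim s_a$. The functions $\pa_\varrho s^\sharp$ and $\pa_\theta\pa_\varrho s^\sharp$ are bounded. The quotient is therefore $O\big((s_a|\sin\phi|)^{-1}\big)$, and its $\theta$-derivative is $O\big((s_a\sin^2\phi)^{-1}\big)$. An integration by parts bounds the contribution of the intervals by $C(s_a\delta)^{-1}$. This proves~\eqref{E:VDC}.

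Now let $a=\int_0^\theta(V^\sharp-\Pi V)\dd\theta'$, which is periodic in $\theta$ and bounded. As $J[\Pi V]=0$, we have $J[e^{-t\T}V]=I[\pa_\theta(Wa)]$. By~\eqref{E:VDC} and~\eqref{E:AMP},
\[
|\pa_\xi a|\lesssim\varrho^{-1}N^{1/2}\,\big|2\xi-|r|\Psi'(|r|)\big|^{-1/2}.
\]
Because $\mu>1$ and $\nu>-\frac12$, the weight $W$ vanishes at both ends of the ray, $\int|\pa_\xi W|\dd\xi\lesssim1$, and $W\varrho^{-1}\lesssim1$. The lemma follows from one application of~\eqref{E:IBPT}.
\end{proof}

\begin{prop}\label{P:KERNEL}
There exist $\eps,C>0$ such that, for all $0\le\ga\le\beta$ and $N\in\DD$,
\begin{equation}\label{E:KBOUND}
\|\K P_Ng\|_{\X^\ga}\le C\eta N^{-\eps}\sup_{t\ge0}\,(t+N)^\ga\|P_Ng(t)\|_\infty .
\end{equation}
Moreover $K(\cdot)u\in\X^\beta$ for every trigonometric polynomial $u\in X$.
\end{prop}

\begin{proof}
Let $u$ lie in the range of $P_N$, with $\|u\|_\infty=1$. After subtracting a constant, which $J$ annihilates, $V_u$ is a cosine polynomial in $|x|$ of degree less than $2N$, with $\|V_u\|_\infty\lesssim N^{-1}$. Its restriction to any line in $\R^3$ is a bounded entire function of exponential type $\lesssim N$. By Bernstein's inequality, $NV_u$ has scale $N$.

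Let $N_1\in\DD\cup\{0\}$ and $Z=1+(t+N_1)/N$. Proposition~\ref{P:KEY} and Lemma~\ref{L:AVERAGE} give
\[
\|P_{N_1}K(t)u\|_\infty\lesssim\frac\eta N\Big(N^{1-\beta}Z^{-\beta}+\min\{Z^{-\beta'},N^{1/2}t^{-1}\}\Big).
\]
For $t\ge N^{3/4}$ the minimum is at most $Z^{-\beta}N^{-(1-\beta/\beta')/4}$. With $\eps=\min\{\beta-1,\frac14(1-\beta/\beta')\}$ we obtain
\begin{equation}\label{E:KPOINT}
\|P_{N_1}K(t)u\|_\infty\lesssim\frac\eta N\big(N^{-\eps}+\mathbf 1_{t\le N^{3/4}}\big)\Big(1+\frac{t+N_1}N\Big)^{-\beta}.
\end{equation}
This implies the last assertion.

To prove~\eqref{E:KBOUND}, we convolve~\eqref{E:KPOINT} with $(N+\tau)^{-\ga}$. After rescaling by $N$, estimate~\eqref{E:CONV} with $a=(t+N_1)/N$ bounds the first contribution by $C\eta N^{-\eps}(N+t+N_1)^{-\ga}$. In the second we have $t-\tau\le N^{3/4}$, so $N+\tau\ge\frac12(N+t)$. This contribution is thus at most
\[
C\eta N^{-1/4}(1+N_1/N)^{-\beta}(N+t)^{-\ga}\le C\eta N^{-\eps}(N+t+N_1)^{-\ga}.\qedhere
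\]
\end{proof}

\section{Quantitative decay}\label{S:DECAY}

\subsection{Small shells}

\begin{proof}[Proof of Theorem~\ref{T:SMALL}]
For small $\eta$, condition~\eqref{E:M} holds by Proposition~\ref{P:MONO}, and all constants above are uniform in $\eta$. Summing~\eqref{E:KBOUND} over $N$ gives $\|\K\|_{\X^\ga\to\X^\ga}\le C\eta$ for $0\le\ga\le\beta$. If $C\eta_0\le\frac12$, we can solve~\eqref{E:VOLTERRA} by a Neumann series. By Corollary~\ref{C:PT},
\begin{equation}\label{E:PERT}
\|g\|_{\X^\ga}\lesssim\|f_0\|_{C^\ga},\qquad\|g-S\|_{\X^\ga}\lesssim\eta\|f_0\|_{C^\ga}.
\end{equation}
The theorem follows from~\eqref{E:EMBED}.
\end{proof}

\subsection{Reduction to finite dimensions}

Let $\eta$ now be arbitrary. Put $Q=\sum_{N\in\DD,\,N\le N_0}P_N$ and $\K_>=\K(\mathrm{Id}-Q)$. By~\eqref{E:KBOUND} we can fix $N_0$ such that $\K_>$ has norm at most $\frac12$ on $\X^\ga$ for all $0\le\ga\le\beta$. Then $\Neu=\sum_{j\ge0}\K_>^j$ is bounded on these spaces. The series also converges locally uniformly in time on any continuous function.

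The range $F$ of $Q$ is finite-dimensional. Define
\[
B(t)u=\Neu[K(\cdot)u](t),\qquad A(t)u=QB(t)u,\qquad u\in F .
\]
By Proposition~\ref{P:KERNEL}, $B(\cdot)u\in\X^\beta$. Since convolution is associative,~\eqref{E:VOLTERRA} implies
\begin{equation}\label{E:REDUCED}
g=\Neu S+B*q,\qquad q=q_0+A*q,\qquad\text{where }q=Qg,\quad q_0=Q\Neu S .
\end{equation}
Write $|q|_\ga=\sup_{t\ge0}(1+t)^\ga|q(t)|$. We have $|A|_\beta<\infty$. By Corollary~\ref{C:PT} and~\eqref{E:CONV}, for $0<\ga\le\beta$,
\begin{equation}\label{E:BACK}
|q_0|_\ga\lesssim\|\Neu S\|_{\X^\ga}\lesssim\|f_0\|_{C^\ga},\qquad\|B*q\|_{\X^\ga}\lesssim|q|_\ga .
\end{equation}
It remains to estimate $q$.

Let $\Gamma f=Q\pa_rU_{|\varphi'|f}$. By~\eqref{E:L2FORCE} this is a bounded map $\HH_0\to F$. Hence $q(t)=\Gamma e^{-t\Lin}f_0$ is bounded, by Lemma~\ref{L:ANTONOV}. Taking Laplace transforms, we find for $\operatorname{Re}\la>0$
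\begin{equation}\label{E:LAPLACE}
\hat q(\la)=\Gamma(\la+\Lin)^{-1}f_0,\qquad D(\la)\hat q(\la)=\hat q_0(\la),\qquad D(\la):=\mathrm{Id}-\hat A(\la).
\end{equation}
The matrix $D$ is continuous on $\{\operatorname{Re}\la\ge0\}$ and tends to $\mathrm{Id}$ at infinity.

For $u\in F$ consider the datum $f_0=\Xi u:=-\eta\T V_u$. Then $S=K(\cdot)u$ and $q_0=A(\cdot)u$, so $D\hat q=(\mathrm{Id}-D)u$. It follows that $D(\la)$ is invertible for $\operatorname{Re}\la>0$, with
\begin{equation}\label{E:DINV}
D(\la)^{-1}=\mathrm{Id}+\Gamma(\la+\Lin)^{-1}\Xi,\qquad|D(\la)^{-1}|\lesssim1+\frac1{\operatorname{Re}\la}.
\end{equation}

\subsection{Poles on the imaginary axis}

We now assume $\mu>2$, so that $\beta>2$. Let $\mathcal Z=\{\la\in i\R:\det D(\la)=0\}$. We use the algebras $\A_\ga$ of Appendix~\ref{A:WIENER}. Factoring out zeros of the characteristic matrix is a standard device for Volterra equations, see~\cite{GLS}.

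\begin{lemma}\label{L:POLE}
Let $\la_0\in\mathcal Z$ and let $\pi_0$ be a projection onto $\ker D(\la_0)$. There is a matrix $\tilde D$, continuous on $\{\operatorname{Re}\la\ge0\}$ and with entries in $\A_{\beta-1}$, such that $\tilde D(\la_0)$ is invertible and
\begin{equation}\label{E:FACTOR}
D(\la)=\tilde D(\la)\big(\mathrm{Id}-\pi_0+(\la-\la_0)\pi_0\big).
\end{equation}
In particular $\mathcal Z$ is finite.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:WIENER}(iii), $D(\la)=D(\la_0)+(\la-\la_0)D_1(\la)$, where $D_1$ is the Laplace transform of a function of size $O((1+t)^{1-\beta})$. The matrix $\tilde D=D(\mathrm{Id}-\pi_0)+D_1\pi_0$ satisfies~\eqref{E:FACTOR}.

Suppose $\tilde D(\la_0)u=0$. As $\delta\to0^+$,
\[
D(\la_0+\delta)\big(\pi_0u+\delta(\mathrm{Id}-\pi_0)u\big)=\delta\tilde D(\la_0+\delta)u=o(\delta).
\]
By~\eqref{E:DINV} this forces $\pi_0u=0$. Then $D(\la_0)u=\tilde D(\la_0)u=0$, so $u=\pi_0u=0$. Hence $\tilde D(\la_0)$ is invertible. The points of the compact set $\mathcal Z$ are therefore isolated.
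\end{proof}

For $\la_0\in i\R$ let $\mathbb P_{\la_0}$ be the orthogonal projection onto $\ker(\la_0+\Lin)$. By the spectral theorem it is the strong limit of $\delta(\la_0+\delta+\Lin)^{-1}$ as $\delta\to0^+$. From~\eqref{E:LAPLACE} and~\eqref{E:FACTOR}, for $f_0\in C^\ga(\Omega)\cap\HH_0$ with $\ga>1$,
\begin{equation}\label{E:RESIDUE}
\Gamma\mathbb P_{\la_0}f_0=\begin{cases}\pi_0\tilde D(\la_0)^{-1}\hat q_0(\la_0),&\la_0\in\mathcal Z,\\0,&\la_0\notin\mathcal Z.\end{cases}
\end{equation}

\begin{lemma}\label{L:EIGEN}
We have $\mathbb P_{\la_0}\ne0$ if and only if $\la_0\in\mathcal Z$. The rank of $\mathbb P_{\la_0}$ is at most $\dim F$.
\end{lemma}

\begin{proof}
If $\la_0\in\mathcal Z$, then~\eqref{E:DINV} and~\eqref{E:FACTOR} give $\Gamma\mathbb P_{\la_0}\Xi=\pi_0\tilde D(\la_0)^{-1}\ne0$.

Next let $\la_0\in i\R$ be arbitrary and let $f_0\in\HH_0$ be smooth. Take the Laplace transform of $g=\Neu S+B*q$ at $\la_0+\delta$, multiply by $\delta$, and let $\delta\to0^+$. Since $\Neu S$ is integrable in time,
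\[
\pa_rU_{|\varphi'|\mathbb P_{\la_0}f_0}=\hat B(\la_0)\,\Gamma\mathbb P_{\la_0}f_0 .
\]
By density and~\eqref{E:L2FORCE}, this holds for all $f_0\in\HH_0$. An eigenfunction annihilated by $\Gamma$ thus generates no force. It would then be an eigenfunction of $\T$ in $\HH_0$, and there are none. So $\Gamma$ is injective on the range of $\mathbb P_{\la_0}$, which bounds the rank. If $\la_0\notin\mathcal Z$, then $\Gamma\mathbb P_{\la_0}=0$ by~\eqref{E:RESIDUE} and density, and hence $\mathbb P_{\la_0}=0$.
\end{proof}

\subsection{Large steady states}

\begin{proof}[Proof of Theorem~\ref{T:LARGE}]
Condition~\eqref{E:M} holds by Proposition~\ref{P:MONO} or by assumption. Part (i) follows from Lemmas~\ref{L:POLE} and~\ref{L:EIGEN}. For (ii) we study $\hat q=D^{-1}\hat q_0$ near each point of $i\R\cup\{\infty\}$.

\emph{Step 1. Points outside $\mathcal Z$.} Near such a point, including $\infty$, Lemma~\ref{L:WIENER}(ii) and Cramer's rule show that $D^{-1}$ agrees with a matrix over $\A_\beta$. So $\hat q$ agrees there with an element of $\A_\ga$ of norm $\lesssim|q_0|_\ga$.

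\emph{Step 2. Points $\la_0\in\mathcal Z$.} Let $u=\tilde D(\la_0)^{-1}\hat q_0(\la_0)$. Since $\mathbb P_{\la_0}f_0=0$, formula~\eqref{E:RESIDUE} gives $\pi_0u=0$. Hence $\hat q_0(\la_0)=D(\la_0)u$. By Lemma~\ref{L:WIENER}(iii),
\[
\hat q_0(\la)-D(\la)u=(\la-\la_0)\hat q_1(\la),\qquad|q_1|_{\ga-1}\lesssim|q_0|_\ga .
\]
From~\eqref{E:FACTOR} we deduce that, near $\la_0$,
\[
\hat q=u+\big(\pi_0+(\la-\la_0)(\mathrm{Id}-\pi_0)\big)\tilde D^{-1}\hat q_1 .
\]
So $\hat q$ agrees near $\la_0$ with an element of $\A_{\ga-1}$ of norm $\lesssim|q_0|_\ga$.

\emph{Step 3. Conclusion.} The formulas above show that $\hat q$ extends to a bounded continuous function on $\{\operatorname{Re}\la\ge0\}$ that vanishes at infinity. Its boundary values are the Fourier transform of $q$. A smooth partition of unity on $i\R\cup\{\infty\}$ now gives
\begin{equation}\label{E:QLOSS}
|q|_{\ga-1}\lesssim|q_0|_\ga .
\end{equation}

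Suppose that no eigenvalue is embedded. As $f_0$ is orthogonal to the eigenfunctions, $\Gamma(\la+\Lin)^{-1}f_0$ is holomorphic in a fixed neighbourhood of $\mathcal Z$, and bounded there by $C\|f_0\|_\HH$. Using this in place of Step 2, we get $|q|_\ga\lesssim\|f_0\|_{C^\ga}$.

In both cases~\eqref{E:REDUCED} and~\eqref{E:BACK} give $\|g\|_{\X^{\ga'}}\lesssim\|f_0\|_{C^\ga}$, and~\eqref{E:EMBED} completes the proof.
\end{proof}

\begin{remark}\label{R:LOWMU}
The reduction and Step 1 use only $\beta>1$. If $1<\mu\le2$ and one knows that $\mathcal Z=\emptyset$, then~\eqref{E:MAIN} holds for $1<\ga\le\beta$ with no smallness assumption.
\end{remark}

\section{Optimality}\label{S:SHARP}

The lower bounds come from data whose force is the Fourier transform of a positive measure.

\begin{lemma}\label{L:POSITIVE}
Let $\mathfrak m$ be a finite positive measure supported in a closed half-line with end point $\om_*$, and let $\alpha>0$. Suppose that $\mathfrak m\{|\om-\om_*|\le\delta\}\gtrsim\delta^\alpha$ for small $\delta$. Then $\check{\mathfrak m}(t)=\int e^{2\pi it\om}\dd\mathfrak m(\om)$ satisfies $\limsup_{t\to\infty}t^\alpha|\check{\mathfrak m}(t)|>0$.
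\end{lemma}

\begin{proof}
We may assume that the half-line is $(-\infty,0]$. Take $\psi\in C_c^\infty(\R)$ with $\psi\ge0$ on $(-\infty,0]$ and $\psi\ge1$ on $[-1,0]$. Modify it on $(0,\infty)$ so that its moments of order at most $\alpha$ vanish. Then $|t|^{-\alpha}\hat\psi(t)$ is integrable, and
\[
1\lesssim\delta^{-\alpha}\int\psi(\om/\delta)\dd\mathfrak m=\int\hat\psi(t)\,\delta^{-\alpha}\check{\mathfrak m}(t/\delta)\dd t .
\]
If $\check{\mathfrak m}(t)=o(|t|^{-\alpha})$, the right-hand side tends to $0$ with $\delta$, by dominated convergence. Since $|\check{\mathfrak m}|$ is even, this proves the lemma.
\end{proof}

For a smooth $\chi\ge0$ define
\[
h_1=\chi(E)\int_0^1p^\sharp e^{-2\pi i\theta}\dd\theta,\qquad f_1=\T h_1=-2\pi i\om h_1 .
\]
Then $e^{-t\T}h_1=e^{2\pi it\om}h_1$. Let $\vartheta$ be the time since the passage through $s_-$, divided by $T$. By~\eqref{E:PHI}, $p$ is odd in $\vartheta$ and $p/\sin(2\pi\vartheta)\approx s_a$. Its first sine coefficient $p_1$ therefore satisfies $p_1\approx s_a$, and
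\[
h_1=\tfrac12\chi(E)\,p_1\big(\sin2\pi\vartheta+i\cos2\pi\vartheta\big).
\]
The part of $h_1$ that is odd in $v$ is thus real and comparable to $\chi(E)p$. Consequently, for fixed $r>0$, the pure transport force of $f_1$ is
\begin{equation}\label{E:S1}
S_1(t,r)=\check{\mathfrak m}_r(t),
\end{equation}
where $\mathfrak m_r$ is the image under $\om$ of a positive measure comparable to $\chi(E)w^2|\varphi'|\dd v$. The data below are complex, but either their real or their imaginary part serves equally well.

\begin{proof}[Proof of Theorem~\ref{T:SHARP}]
\emph{Proof of (ii).} For $\eta=0$ we have $g=S$, and $\om$ is a strictly decreasing function of $E$ with nonzero derivative. Take $\chi=1$ and $r\in(\Rmin,\Rmax)$. The measure $\mathfrak m_r$ lies in $[\om(E_0),\infty)$ and has mass $\gtrsim\delta^\mu$ within distance $\delta$ of the end point. Apply Lemma~\ref{L:POSITIVE}.

\emph{Proof of (iii).} Given $t\ge1$, let $f_0=e^{t\T}\T p=(\T p)^\sharp(\cdot,-t\om)$. Then $\|f_0\|_{C^j}\lesssim t^j$ for integers $j\le n$, so $\|f_0\|_{C^\ga}\lesssim t^\ga$ by interpolation. We have $S(t)=J[p]$, and $\|J[p]\|_\infty\ge c>0$ uniformly in small $\eta$. By~\eqref{E:PERT}, $\|g(t)\|_\infty\ge c-C\eta$.

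\emph{Proof of (i).} Here $\beta=\nu+\frac52>2$.

\emph{Step 1. Pure transport.} Take $\chi\not\equiv0$ compactly supported in $(\min\Psi,E_0)$. Then $f_1$ is smooth. Choose $r>0$ with $\chi(\Psi(r))>0$. By~\eqref{E:M}, the function $\om(re_1,\cdot)$ is maximal at $v=0$. The mass of $\mathfrak m_r$ within distance $\delta$ of this maximum is
\[
\gtrsim\int_{|v|^2\le c\delta}w^2|x\times v|^{2\nu}\dd v\approx\delta^{\beta}.
\]
By~\eqref{E:S1} and Lemma~\ref{L:POSITIVE},
\begin{equation}\label{E:TAIL}
c_*:=\limsup_{t\to\infty}t^\beta\|S_1(t)\|_\infty>0 .
\end{equation}

On the other hand, for each fixed $N\in\DD$,
\begin{equation}\label{E:LOWFREQ}
\|P_NS_1(t)\|_\infty=o(t^{-\beta}).
\end{equation}
Indeed, a Fourier coefficient of $S_1(t)$ is an integral in $(r,\xi,\sigma)$ with phase $2\pi t\om$. Where $\xi$ is bounded away from $0$ we integrate by parts in $\xi$. Where $\xi$ is small, $\Psi=E-\xi$ is bounded away from its minimum on the support of $\chi$. Since $sy'-y$ is strictly increasing, the minimum is the only critical point of $\Psi$, so $|\pa_r\Psi|\gtrsim1$ there. We have $\pa_r\om=\pa_r\Psi\,\pa_E\om+O(\xi)$, and $|\pa_E\om|\gtrsim1$ near $L=L_0$ by~\eqref{E:M}. So in this region we integrate by parts in $r$. Both contributions decay faster than any power of $t$.

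\emph{Step 2. Pre-mixed data.} Let $\zeta_1,\dots,\zeta_m$ be a basis of the span of the eigenfunctions. By density there are smooth $\phi_i\in\HH_0$ with $\langle\phi_i,\zeta_j\rangle_\LL=\delta_{ij}$. For $\tau>0$ set
\[
f_0^\tau=e^{-\tau\T}f_1-\sum_{j}c_j(\tau)\phi_j,\qquad c_j(\tau)=\langle e^{2\pi i\tau\om}f_1,\zeta_j\rangle_\LL .
\]
These data are smooth and orthogonal to the eigenfunctions. By~\eqref{E:M} and the Riemann-Lebesgue lemma, $c_j(\tau)\to0$ as $\tau\to\infty$. The corresponding source is thus $S^\tau=S_1(\cdot+\tau)+o(1)$ in $\X^\beta$.

For each $N\in\DD$, the quantity $\sup_t(t+N)^\beta\|P_NS_1(t+\tau)\|_\infty$ is bounded by $\|S_1\|_{\X^\beta}$. It tends to $0$ as $\tau\to\infty$, by~\eqref{E:LOWFREQ}. Hence $QS^\tau\to0$ in $\X^\beta$ and, by~\eqref{E:KBOUND}, also $\K_>S^\tau\to0$. It follows that
\begin{equation}\label{E:NS}
\Neu S^\tau=S_1(\cdot+\tau)+o(1)\ \text{ in }\X^\beta,\qquad|q_0^\tau|_\beta\to0 .
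\end{equation}
Since $\beta-1>1$, estimate~\eqref{E:QLOSS} gives $\|q^\tau\|_{L^1}\to0$.

\emph{Step 3. Conclusion.} Suppose that $\|g^\tau(t)\|_\infty=o(t^{-\beta})$ for every $\tau$. Then $q^\tau=Qg^\tau$ is also $o(t^{-\beta})$. Splitting the convolution at $t/2$, we get
\[
\limsup_{t\to\infty}t^\beta\|B*q^\tau(t)\|_\infty\lesssim\|q^\tau\|_{L^1}.
\]
By~\eqref{E:REDUCED},~\eqref{E:TAIL} and~\eqref{E:NS}, $\limsup_{t\to\infty}t^\beta\|g^\tau(t)\|_\infty\ge c_*-o(1)$ as $\tau\to\infty$. This is a contradiction, so one of the data $f_0^\tau$ has the required property.
\end{proof}

\appendix
\section{A weighted Wiener algebra}\label{A:WIENER}

For $\ga>1$ let $\A_\ga$ consist of the functions $a(\la)=c+\int_\R e^{-\la t}u(t)\dd t$ on $i\R$ for which
\[
\|a\|_\ga:=|c|+\operatorname*{ess\,sup}_t(1+|t|)^\ga|u(t)|<\infty .
\]
We set $a(\infty)=c$. The following facts are classical; the argument for (ii) is Brandenburg's~\cite{Br}.

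\begin{lemma}\label{L:WIENER}
\begin{itemize}
\item[(i)] Up to an equivalent norm, $\A_\ga$ is a Banach algebra. It contains $C_c^\infty(i\R)$.
\item[(ii)] If $a\in\A_\ga$ does not vanish at a point of $i\R\cup\{\infty\}$, there is $b\in\A_\ga$ with $ab=1$ near that point.
\item[(iii)] Let $u$ be defined on $[0,\infty)$ with $|u|_\ga<\infty$, and let $\la_0\in i\R$. Then $\hat u(\la)-\hat u(\la_0)=(\la-\la_0)\hat u_1(\la)$ for $\operatorname{Re}\la>0$, where $|u_1|_{\ga-1}\lesssim|u|_\ga$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|a\|_W=|c|+\|u\|_{L^1}$. Splitting the convolution gives
\[
\|ab\|_\ga\lesssim\|a\|_\ga\|b\|_W+\|a\|_W\|b\|_\ga ,
\]
which implies (i). It also gives $\|a^{2j}\|_\ga\lesssim\|a^j\|_\ga\|a\|_W^j$. So the spectral radius of $a$ in $\A_\ga$ is at most $\|a\|_W$.

Suppose $a$ has no zero on $i\R\cup\{\infty\}$. Wiener's theorem says that $1/a$ is a constant plus the transform of an $L^1$ function. By density there is $b\in\A_\ga$ with $\|1-ab\|_W<1$. Then $ab$, and hence $a$, is invertible in $\A_\ga$. To obtain (ii), normalise $a$ to equal $1$ at the given point. Then apply this to $1+\chi(a-1)$, where $\chi$ is a smooth cutoff to a small neighbourhood of the point.

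For (iii) take $u_1(t)=-\int_t^\infty e^{\la_0(t-\tau)}u(\tau)\dd\tau$.
\end{proof}

\end{document}
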